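\documentclass[12pt, a4paper]{amsart}

\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb, amsmath, amsthm, enumerate}
\usepackage[pdfborder={0 0 0}]{hyperref}

\newtheorem{intro_thm}{Theorem}
\newtheorem{intro_cor}[intro_thm]{Corollary}
\newtheorem{intro_quest}{Question}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{rem}[lemma]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\A}{\mathcal{A}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Sig}{Sig}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\SL}{SL}

\begin{document}

\title[Hyperbolic groups and the geography of 4-manifolds]{Aspherical 4-manifolds with hyperbolic fundamental group and their geography}
\author{Claude}
\date{Autonomous unpublished manuscript}

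\begin{abstract}
We prove that every closed oriented aspherical 4-manifold with Gromov hyperbolic fundamental group satisfies $\chi\geq|\sigma|+2$. In particular its Euler characteristic is positive, which establishes the strict form of the Hopf--Thurston conjecture for hyperbolic groups in dimension four. The main step holds in every dimension $n\geq 4$: on the universal cover of a closed aspherical $n$-manifold with hyperbolic fundamental group, zero is not in the spectrum of the Laplacian in degree one.
\end{abstract}

\maketitle

\section{Introduction}

Asphericity is expected to determine the sign of the Euler characteristic of a closed even-dimensional manifold, and negative curvature is expected to prevent it from vanishing.
In dimension 4, the first expectation has recently been confirmed.
The preprint \cite{OAI26} proves the Singer conjecture in this dimension, and deduces the Gromov--L\"uck inequality
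\begin{equation}\label{eq:GL}
\chi(X)\geq|\sigma(X)|
\end{equation}
between the Euler characteristic and the signature of every closed oriented aspherical 4-manifold $X$.
For the history of this inequality, see \cite{Lue02, Edm20, OAI26}.
The next problem is to understand the case of equality.

\begin{intro_quest}\label{quest:equality}
Which closed oriented aspherical 4-manifolds satisfy $\chi=|\sigma|$?
\end{intro_quest}

Question~\ref{quest:equality} contains two older problems.
The first is whether $\chi$ can vanish when the fundamental group is Gromov hyperbolic. For Riemannian metrics of negative curvature it cannot, by an argument of Milnor \cite{Che55}.
The second is Edmonds's conjecture that some closed oriented aspherical 4-manifold has $\chi=1$ \cite[Conjecture~1]{Edm20}. By \eqref{eq:GL} and parity, such a manifold has $|\sigma|=1$.
We answer Question~\ref{quest:equality} for hyperbolic groups.

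\begin{intro_thm}\label{thm:strict}
Let $X$ be a closed connected oriented aspherical topological 4-manifold whose fundamental group is Gromov hyperbolic. Then
\[
\chi(X)\geq|\sigma(X)|+2.
\]
\end{intro_thm}

Equality holds for fake projective planes \cite{Mum79}, which have $\chi=3$ and $\sigma=1$.
For K\"ahler surfaces, Theorem~\ref{thm:strict} follows from work of Gromov \cite{Gro91}.
To our knowledge, the inequality $\chi>|\sigma|$ is new even for negatively curved Riemannian manifolds, and the inequality $\chi>0$ was not known under the sole assumption that the fundamental group is hyperbolic.

Recall that an \emph{aspherical filling} of a closed oriented aspherical 3-manifold $M$ is a compact connected oriented aspherical 4-manifold with $\pi_1$-injective boundary $M$. Edmonds \cite{Edm20} asked whether one can always be found with $\chi=0$.

\begin{intro_cor}\label{cor:positive}
\begin{enumerate}[(1)]
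\item Every closed aspherical 4-manifold with hyperbolic fundamental group, orientable or not, has positive Euler characteristic.
\item Let $W$ be an aspherical filling such that $\pi_1(W)$ is hyperbolic and the boundary subgroups form a malnormal family of quasiconvex subgroups. Then $\chi(W)\geq 1$.
\end{enumerate}
\end{intro_cor}
\begin{proof}
For (1), pass to the orientation cover. For (2), the double of $W$ is aspherical, has Euler characteristic $2\chi(W)$, and has hyperbolic fundamental group by the combination theorem \cite{BF92}.
\end{proof}

We do not settle Question~\ref{quest:equality} for non-hyperbolic groups.
Capovilla \cite{Cap25} has proposed a construction of aspherical manifolds with $\chi=\sigma>0$ whose fundamental groups contain $\Z^2$, and his paper was the starting point of this work.
However, one of its building blocks is incompatible with the $L^2$-signature (see Remark~\ref{rem:capovilla}), so we regard Edmonds's conjecture as open.\\

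The Singer conjecture says that $L^2$-cohomology vanishes outside the middle degree, whereas Theorem~\ref{thm:strict} requires us to produce classes in the middle degree.
Index theory produces them once vanishing is strengthened to a \emph{spectral gap}. This principle goes back to \cite{Gro91}, see also \cite{Lot96}.
Most of our work is devoted to the gap, which we obtain in every dimension $n\geq4$.
For a finite CW complex $Y$, let $\Delta_i$ be the Laplacian on the square-summable cellular $i$-cochains of its universal cover.

\begin{intro_thm}\label{thm:gap}
Let $\Gamma$ be a hyperbolic Poincar\'e duality group of dimension $n\geq4$. Then $\Delta_1$ is invertible for every finite connected CW complex with fundamental group $\Gamma$. Consequently, $H^1(\Gamma;\pi)=0$ for every unitary representation $\pi$ that is weakly contained in the regular representation.
\end{intro_thm}

By \cite{GS91}, it follows that zero is not in the spectrum of the Hodge Laplacian on 1-forms on the universal cover of any closed negatively curved manifold of dimension at least 4.
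This was known under pinching assumptions \cite{DX84} and in the K\"ahler case \cite{Gro91}.
It is false for simply connected manifolds of pinched negative curvature in general \cite{And85}, so the cocompact group action is essential.
It is also false for the hyperbolic spaces $\mathbb H^2$ and $\mathbb H^3$.

The proof of Theorem~\ref{thm:gap} goes as follows.
If there is no gap, a limit of almost harmonic cochains gives a harmonic function on $\Gamma$ whose energy on balls grows polynomially.
From it we construct a non-constant continuous function on $\partial\Gamma$ with a similar bound.
If level sets of two such functions crossed, they would meet along a continuum, because $\partial\Gamma$ has dimension at least 3. For a positive measure set of levels, this would cost exponential energy.
Hence generic level sets do not cross, and they give uncountably many cut points in an equivariant quotient of $\partial\Gamma$. This contradicts a theorem of Bowditch \cite{Bow99}.

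The closest earlier argument is that of \cite{OAI26}, which also combines an area estimate for pairs of functions with Bowditch's theory of cut points. It concerns functions of finite energy, whereas ours may have infinite energy, and their gradients need not tend to zero.
Quotients of $\partial\Gamma$ defined by functions of controlled energy were studied by Bourdon and Kleiner \cite{BK15}.

In Section~\ref{sec:harmonic} we construct the harmonic function, and in Section~\ref{sec:boundary} we pass to the boundary.
Theorem~\ref{thm:gap} is proved in Section~\ref{sec:cutting}, and Theorem~\ref{thm:strict} in Section~\ref{sec:signature}. Neither proof uses \cite{OAI26}.

\section{Constructing harmonic functions}\label{sec:harmonic}

In this section we fix notation and show that the failure of Theorem~\ref{thm:gap} produces a harmonic function of small energy.

Until the end of Section~\ref{sec:cutting}, $\Gamma$ is a hyperbolic Poincar\'e duality group of dimension $n\geq4$. In particular, it is torsion-free and non-amenable.
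We fix a finite symmetric generating set $S\not\ni1$, so large that the Cayley graph becomes simply connected when its triangles are filled in, and we set $N=|S|$.
A subset of $\Gamma$ is \emph{connected} if it spans a connected subgraph.
We write $d$ for the word metric, $|x|=d(1,x)$, and $(x|y)$ for the Gromov product based at $1$.
Let $Z=\partial\Gamma$ and $\bar\Gamma=\Gamma\cup Z$.
The group acts on functions by $(gf)(x)=f(g^{-1}x)$, and for $f\colon\Gamma\to\R$ we set
\[
|\nabla f|(x)=\max_{s\in S}|f(xs)-f(x)|.
\]
We use the following standard facts.

\begin{enumerate}[(H1)]
\item If $g_i\to\alpha\in Z$ and $g_i^{-1}\to\beta\in Z$, then the maps $g_i$ converge to $\alpha$ uniformly on compact subsets of $\bar\Gamma\setminus\{\beta\}$. The action on $Z$ is minimal. The stabilizer $C$ of a point of $\bar\Gamma$ is trivial or infinite cyclic, and is quasiconvex. Its limit set $P$ is empty or consists of two points fixed by $C$, and $gP\cap P=\emptyset$ for $g\notin C$.

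\item Fix $q<1$ close enough to $1$, and give the edge $\{x,y\}$ length $q^{\min(|x|,|y|)}$. The completion of $\Gamma$ in the resulting path metric $\varrho$ is $\bar\Gamma$, and $\varrho(x,y)$ is comparable to $q^{(x|y)}$ for distinct $x,y\in\bar\Gamma$ \cite[Chapter~4]{BHK01}. The space $(Z,\varrho)$ is doubling \cite{BS00}, and each element of $\Gamma$ acts on it by a bi-Lipschitz map. We write $B(\xi,r)$ for open $\varrho$-balls.

\item The left regular representation $\lambda$ has the rapid decay property \cite{Jol90, dlH88}: there is a polynomial $p$ such that $\|\lambda(\varphi)\|\leq p(r)\|\varphi\|_2$ for every function $\varphi$ supported in $\{g:|g|\leq r\}$.

\item The simple random walk $(w_t)$ started at $x$ converges almost surely to a point of $Z$, whose law $\nu_x=x\nu_1$ has no atoms and has full support \cite{Kai00}. For every Borel set $E$, the function $x\mapsto\nu_x(E)$ is harmonic, so $\nu_y\leq N\nu_x$ for adjacent $x,y$. By (H1), $\nu_x$ converges weakly to the Dirac mass at $\xi$ when $x\to\xi\in Z$.
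\end{enumerate}

The assumption $n\geq4$ enters through the next lemma.

\begin{lemma}\label{lem:duality}
The space $Z$ is locally connected. If $F\subset Z$ is compact and totally disconnected, then $Z\setminus F$ is connected and $\check H^1(Z\setminus F;\F_2)=0$.
\end{lemma}
\begin{proof}
The group $\Gamma$ is one-ended, so $Z$ is locally connected \cite{BM91, Swa96}.
By \cite{BM91} and \cite[Theorem~2.8]{Bes96}, $Z$ is a homology $(n-1)$-manifold over $\F_2$ with the \v Cech cohomology of $S^{n-1}$.
Poincar\'e duality for homology manifolds \cite[Sections~V.9 and V.16]{Bre97} identifies $\check H^i(Z,Z\setminus F;\F_2)$ with the dual of $\check H^{n-1-i}(F;\F_2)$.
Since $F$ has dimension at most zero, this group vanishes for $i\leq n-2$, and in particular for $i\leq2$.
The claim follows from the exact sequence of the pair.
\end{proof}

Let $\U$ be the Hilbert space ultrapower of $\ell^2\Gamma$ along a non-principal ultrafilter on $\N$, and let $\pi$ be the representation on $\U$ induced by $\lambda$.
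Then $\|\pi(\varphi)\|\leq\|\lambda(\varphi)\|$ for every $\varphi\in\mathbb C\Gamma$.
By Kesten's theorem,
\begin{equation}\label{eq:kesten}
\Big\|\frac1N\sum_{s\in S}\pi(s)\Big\|\leq\theta:=\Big\|\frac1N\sum_{s\in S}\lambda(s)\Big\|<1.
\end{equation}

\begin{lemma}\label{lem:ultra}
Let $Y$ be a finite connected CW complex with fundamental group $\Gamma$. If $H^i(Y;\U)=0$, then $\Delta_i$ is invertible.
\end{lemma}
\begin{proof}
Otherwise there are unit vectors $a_j\in C^i(Y;\ell^2\Gamma)$ with $\Delta_ia_j\to0$.
They define a unit vector $a\in C^i(Y;\U)$ that is killed by the Laplacian.
Thus $a$ is a non-zero cocycle orthogonal to all coboundaries, and $H^i(Y;\U)\neq0$.
\end{proof}

Our goal is therefore to prove that $H^1(\Gamma;\U)=0$.

\begin{lemma}\label{lem:harmonic}
Suppose that $H^1(\Gamma;\U)\neq0$. Then there are a non-constant harmonic function $f\colon\Gamma\to\R$, a subgroup $C$ which is the stabilizer of a point of $\bar\Gamma$, and constants $K,k$ such that:
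\begin{enumerate}[(a)]
\item $\sum_{z:\,d(x,z)\leq r}|\nabla f|(z)^2\leq K(1+r)^k$ for all $x\in\Gamma$ and $r\geq0$;
\item $|\nabla f|(x)\to0$ as $d(x,C)\to\infty$;
\item for every starting point, the martingale $f(w_t)$ is bounded in $L^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $b\colon\Gamma\to\U$ be a cocycle, $b(gh)=b(g)+\pi(g)b(h)$, which is not a coboundary.
By \eqref{eq:kesten}, we may add a coboundary to arrange that $\sum_{s\in S}b(s)=0$.
For $v\in\U$, the function $f(g)=\operatorname{Re}\langle b(g),v\rangle$ satisfies
\[
f(gs)-f(g)=\operatorname{Re}\langle\pi(g)b(s),v\rangle,
\]
so it is harmonic.

Properties (a) and (c) hold for every $v$.
Indeed, fix $x$ and $s$. Let $\varphi(g)$ be the complex conjugate of $\langle\pi(xg)b(s),v\rangle$ for $|g|\leq r$, and zero otherwise. By (H3),
\[
\|\varphi\|_2^2=\langle\pi(x)\pi(\varphi)b(s),v\rangle\leq p(r)\,\|\varphi\|_2\,\|b(s)\|\,\|v\|,
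\]
which gives (a).
The $t$-step transition probabilities are at most $\theta^t$, so (a) gives $\mathbb E\,|f(w_{t+1})-f(w_t)|^2\leq K\theta^t(1+t)^k$. This is summable in $t$, which gives (c).

It remains to choose $v$ and $C$.
The continuous functions on $\bar\Gamma$ act by multiplication on $\ell^2\Gamma$, hence on $\U$.
By the spectral theorem, this action is given by a projection-valued Borel measure $Q$ on $\bar\Gamma$, and $\pi(g)Q(E)\pi(g)^{-1}=Q(gE)$.

Suppose first that $v=Q(\{\xi\})b(s_0)$ is non-zero for some $\xi\in\bar\Gamma$ and $s_0\in S$. Let $C$ be the stabilizer of $\xi$.
Then $f(s_0)-f(1)=\|v\|^2\neq0$, and
\[
|\langle\pi(g)b(s),v\rangle|\leq\|Q(\{g^{-1}\xi\})b(s)\|\,\|v\|.
\]
The right-hand side depends only on the coset $Cg$ and is square-summable over these cosets. This gives (b).

Suppose now that $Q(\{\xi\})b(s)=0$ for all $\xi$ and $s$. Take $C$ trivial and $v=b(s_0)\neq0$, so that again $f(s_0)\neq f(1)$.
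Every sequence tending to infinity in $\Gamma$ has a subsequence with $g_i\to\alpha$ and $g_i^{-1}\to\beta$.
Let $U$ and $V$ be open neighborhoods of $\alpha$ and $\beta$.
For large $i$ we have $g_i(\bar\Gamma\setminus V)\subset U$, hence
\[
|\langle\pi(g_i)b(s),v\rangle|\leq\|Q(V)b(s)\|\,\|v\|+\|b(s)\|\,\|Q(U)v\|.
\]
The right-hand side tends to zero as $U$ and $V$ shrink. This gives (b).
\end{proof}

We will use harmonic functions to cut $\Gamma$ into two connected pieces.
Let $h\colon\Gamma\to\R$ and suppose that $h(x_0)<s<h(x_1)$.
Let $A_s$ be the component of $\{h>s\}$ containing $x_1$, and let $\Omega_s$ be the component of $\Gamma\setminus A_s$ containing $x_0$.
The sets $\Omega_s$ increase with $s$.
A \emph{cut edge} is an edge joining $\Omega_s$ to its complement, and $\tau_s$ denotes the set of endpoints of cut edges.

\begin{lemma}\label{lem:cuts}
\begin{enumerate}[(a)]
\item A cut edge from $y\in\Omega_s$ to $y'$ satisfies $h(y)\leq s<h(y')$.
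\item The sets $\Omega_s$, $\Gamma\setminus\Omega_s$ and $\tau_s$ are connected.
\item If $h$ is harmonic and $h(w_t)$ is bounded in $L^2$ for every starting point, then both $\Omega_s$ and $\Gamma\setminus\Omega_s$ accumulate at infinitely many points of $Z$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (a) we have $y'\in A_s$ and $y\notin A_s$, which gives the two inequalities.

The complement of $\Omega_s$ is the union of $A_s$ and of connected sets adjacent to $A_s$, so it is connected.
Every triangle contains either no cut edge or two cut edges with a common vertex.
Hence the cut edges in one component of $\tau_s$ form a cocycle modulo $2$.
By simple connectivity this is the coboundary of a function, which must be constant on $\Omega_s$ and on its complement.
So that component contains every cut edge, and (b) follows.

If the walk started at $x_0$ left $\Omega_s$ almost surely, then optional stopping and (a) would give $h(x_0)\geq s$.
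So it stays in $\Omega_s$ with positive probability.
Likewise, the walk started at $x_1$ stays outside $\Omega_s$ with positive probability.
Since the measures $\nu_x$ have no atoms, (c) follows.
\end{proof}

\section{Passing to the boundary}\label{sec:boundary}

In this section we turn the function of Lemma~\ref{lem:harmonic} into a continuous function on $Z$.

Let $u$ be a bounded real function defined on $Z$ minus a finite set. We write $\osc_Eu$ for its oscillation on the part of $E$ where it is defined. For $m\in\N$, set
\[
\mathcal E_m(u)=\sup\ \sum_i\big(\osc_{B(\xi_i,q^m)}u\big)^2,
\]
where the supremum is taken over all $q^m$-separated families $(\xi_i)$ in $Z$.
We call $u$ \emph{tame} if $\mathcal E_m(u)$ grows at most polynomially in $m$.
Products of tame functions are tame, and so are their compositions with Lipschitz functions $\R\to\R$.
Translates of tame functions are also tame. Indeed, $\Gamma$ acts by bi-Lipschitz maps and, for fixed $j$, the doubling property splits every $q^{m+j}$-separated set into a bounded number of $q^{m-j}$-separated sets.

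For the rest of the section we assume that $H^1(\Gamma;\U)\neq0$. We take $f$ and $C$ from Lemma~\ref{lem:harmonic}, and let $P$ be the limit set of $C$.
For each $\xi\in Z$ we choose a geodesic ray from $1$ to $\xi$, and denote by $\xi(m)$ its vertex at distance $m$ from $1$.
The symbol $\lesssim$ means an inequality up to a factor depending only on $\Gamma$, $S$, $q$ and the constants $K,k$ of Lemma~\ref{lem:harmonic}.

Let $L$ be a large constant depending only on $\Gamma$, $S$ and $q$, to be specified in the proof of Lemma~\ref{lem:CL}. For $x\in\Gamma$ and $j\geq0$, set
\[
D_j(x)=\{z\in\Gamma: d(x,z)\leq j+L,\ |z|\geq|x|+j-L\},
\]
\[
\omega_f(x)=\sum_{j\geq0}q^{j/2}\Big(\sum_{z\in D_j(x)}|\nabla f|(z)^2\Big)^{1/2}.
\]
If $z\in D_j(x)$, then $x$ lies within bounded distance of any geodesic from $1$ to $z$. So, for given $z$ and $j$, only boundedly many $x$ of a given length have this property.
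The Cauchy--Schwarz inequality and Lemma~\ref{lem:harmonic}(a) therefore give
\begin{equation}\label{eq:omega_sum}
\sum_{|x|=m}\omega_f(x)^2\lesssim\sum_{j\geq0}q^{j/2}(1+m+j+L)^k\lesssim(1+m)^k.
\end{equation}
The translates $cf$, for $c\in C$, satisfy Lemma~\ref{lem:harmonic}(a) and (b) uniformly in $c$. By dominated convergence,
\begin{equation}\label{eq:omega_decay}
\sup_{c\in C}\omega_{cf}(x)\to0\qquad\text{as }d(x,C)\to\infty.
\end{equation}

The next statement is a discrete version of the classical Courant--Lebesgue lemma. It applies to any function on $\Gamma$ in place of $f$.

\begin{lemma}\label{lem:CL}
For every $\xi\in Z$ and $m\in\N$, there are $r\in[q^m,2q^m]$ and a connected set $\Sigma\subset\Gamma$ such that $\osc_\Sigma f\lesssim\omega_f(\xi(m))$ and $\Sigma$ contains both endpoints of every edge leaving $B(\xi,r)$.
\end{lemma}
\begin{proof}
Write $x=\xi(m)$, and let $r\in[q^m,2q^m]$.
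A vertex $y'\in B(\xi,r)$ satisfies $q^{|y'|}\leq\varrho(y',\xi)<2q^m$.
Hence each endpoint $y$ of an edge leaving the ball satisfies
\[
\varrho(y,\xi)\lesssim q^m,\qquad|\varrho(y,\xi)-r|\leq q^{|y|-1}.
\]
If $|y|>m$, choose a geodesic from $1$ to $y$, and let $y_j$ be its vertex of length $m+j$, for $0\leq j\leq|y|-m$.
Since $\varrho(y_j,y)\leq q^{m+j}/(1-q)$, we have
\[
|\varrho(y_j,\xi)-r|\leq\kappa q^{m+j},\qquad\text{where }\kappa=q^{-1}+(1-q)^{-1}.
\]
By (H2) and hyperbolicity, the Gromov products of $y$ and of the $y_j$ with $x$ are at least $m$ minus a constant.
We choose $L$ so large that this implies $y_j\in D_j(x)$ when $|y|>m$, and $y\in D_0(x)$ when $|y|\leq m$.

Let $\Sigma$ be the union of the word-metric ball $D_0(x)$ with all the segments from $y_0$ to $y$. It is connected and contains all the endpoints $y$.
Let $M_j(r)$ be the maximum of $|\nabla f|(z)$ over those $z\in D_j(x)$ with $|\varrho(z,\xi)-r|\leq\kappa q^{m+j}$, or zero if there are none. On $\Sigma$ we have
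\[
|f-f(x)|\leq L\,\omega_f(x)+\sum_{j\geq0}M_j(r).
\]
A given $z$ occurs in the definition of $M_j(r)$ for a proportion at most $2\kappa q^j$ of the radii $r\in[q^m,2q^m]$.
So the average of $M_j(r)^2$ is at most $2\kappa q^j\sum_{z\in D_j(x)}|\nabla f|(z)^2$.
It follows that the average of $\sum_jM_j(r)$ is at most $\sqrt{2\kappa}\,\omega_f(x)$, and we choose $r$ for which this bound holds.
\end{proof}

We call a function $u\colon Z\setminus P\to\R$ \emph{admissible} if it is tame and the family $\{cu:c\in C\}$ is equicontinuous at every point of $Z\setminus P$.

\begin{lemma}\label{lem:admissible}
There is a non-constant admissible function.
\end{lemma}
\begin{proof}
Choose $x_0,x_1\in\Gamma$ and real numbers with $f(x_0)<s_0<s_1<f(x_1)$. Form the sets $\Omega_s$ of Lemma~\ref{lem:cuts} for $h=f$, and define
\[
u(y)=\inf\{s\in[s_0,s_1]:y\in\Omega_s\}
\]
for $y\in\Gamma$, with $u(y)=s_1$ if there is no such $s$.
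We claim that, if $B(\xi,2q^m)$ contains neither $x_0$ nor $x_1$, then
\begin{equation}\label{eq:osc}
\osc_{\Gamma\cap B(\xi,q^m)}u\lesssim\omega_f(\xi(m)).
\end{equation}
Take $r$ and $\Sigma$ from Lemma~\ref{lem:CL}, and set $J=[\inf_\Sigma f,\sup_\Sigma f]$.
If $s\in[s_0,s_1]\setminus J$, then $\Sigma$ spans no cut edge of $\Omega_s$. So one of the sets $\Omega_s$ and $\Gamma\setminus\Omega_s$ is disjoint from $\Sigma$.
That set is connected and contains $x_0$ or $x_1$, hence it is disjoint from $B(\xi,r)$.
On the other hand, if $y,y'\in B(\xi,r)$ and $u(y)<s<u(y')$, then $y\in\Omega_s$ and $y'\notin\Omega_s$.
Every such $s$ must therefore lie in $J$, which proves \eqref{eq:osc}.

The same argument applies to $cu$, with $cf$, $cx_0$, $cx_1$ in place of $f$, $x_0$, $x_1$.
Let $\xi\in Z\setminus P$. Then $d(\xi(m),C)\to\infty$, and $B(\xi,2q^m)$ is disjoint from $C\{x_0,x_1\}$ for large $m$.
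By \eqref{eq:omega_decay}, the function $u$ extends continuously to $Z\setminus P$, and the translates $cu$ are equicontinuous there.
We keep the name $u$ for the resulting function on $Z\setminus P$.

For large $m$, the estimate \eqref{eq:osc} holds for all $\xi\in Z$.
By the doubling property, the map $\xi\mapsto\xi(m)$ is boundedly many-to-one on $q^m$-separated sets. Hence $u$ is tame by \eqref{eq:omega_sum}.
Finally, $u=s_0$ on $\Omega_{s_0}$ and $u=s_1$ on $\Gamma\setminus\Omega_{s_1}$. By Lemma~\ref{lem:cuts}(c), both values are attained on $Z\setminus P$.
\end{proof}

If $C$ is infinite, the function $u$ may be discontinuous at the two points of $P$. We now remove these singularities.

\begin{lemma}\label{lem:continuous}
There is a non-constant continuous tame function on $Z$.
\end{lemma}
\begin{proof}
For an admissible function, consider the set of points of $P$ to which it does not extend continuously.
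Choose a non-constant admissible $u$ for which this set $P_0$ is minimal.
We suppose that $P_0$ contains a point $p$, and derive a contradiction.

\smallskip
\emph{Step 1: for $g\notin C$ and $\xi\notin P\cup gP$, we have}
\begin{equation}\label{eq:alternative}
u(\xi)=u(gp)\qquad\text{or}\qquad u(g^{-1}\xi)=u(g^{-1}p).
\end{equation}
Set $v=gu$. Since $gP\cap P=\emptyset$, the function $u$ is continuous at $gP$ and $v$ is continuous at $P$.
For $p'\in P_0$, consider the tame function
\[
\psi=\dist\big(u,u(gP_0)\big)\cdot|v-v(p')|.
\]
It extends continuously by zero to $gP_0\cup\{p'\}$. It also extends continuously to $gP\setminus gP_0$ and to $P\setminus P_0$, because both factors do.
By (H1), the oscillation of $cv$ on any compact subset of $Z\setminus P$ tends to zero as $c\to\infty$ in $C$. Therefore $\psi$ is admissible.
By the minimality of $P_0$ it is constant, hence zero.

By Lemma~\ref{lem:duality}, $Z\setminus P$ is connected, so $u$ takes infinitely many values.
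Thus the first factor of $\psi$ is non-zero at some $\xi\notin P\cup gP$, and then $v(p')=v(\xi)$ for every $p'\in P_0$.
In other words, $u$ is constant on $g^{-1}P_0$.
This holds for every $g\notin C$, so $u(gP_0)=\{u(gp)\}$. Now the equality $\psi=0$, for $p'=p$, is \eqref{eq:alternative}.

\smallskip
\emph{Step 2: far from $C$, the measure $\nu_y$ is concentrated on two classes.}
For $\xi,\xi'\in Z\setminus P$, write $\xi\sim\xi'$ if $u(c\xi)=u(c\xi')$ for all $c\in C$. The group $C$ permutes the equivalence classes.
Applying \eqref{eq:alternative} to the elements $cgc'$ and the points $c\xi$, for all $c,c'\in C$, we obtain
\[
\xi\sim gp\qquad\text{or}\qquad g^{-1}\xi\sim g^{-1}p
\]
whenever $g\notin C$ and $\xi\notin P\cup gP$.

Let $T\subset Z^3$ be the set of triples of pairwise inequivalent points.
In such a triple, at least two points are not equivalent to $gp$. If the triple avoids $gP$, the images of these two points under $g^{-1}$ are equivalent.
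Hence $T\cap gT$ is a null set for $g\notin C$, and
\[
\sum_{Cy\in C\backslash\Gamma}\nu_y^{\otimes3}(T)=\sum_{Cy\in C\backslash\Gamma}\nu_1^{\otimes3}(y^{-1}T)\leq1.
\]
Set $\delta=1/(5N^2)$, and choose an integer $R$ such that $\nu_y^{\otimes3}(T)<\delta^2$ whenever $d(y,C)\geq R$.
If the union of any two classes had $\nu_y$-measure at most $1-\delta$, sampling three points one after another would give $\nu_y^{\otimes3}(T)\geq\delta^2$.
So, when $d(y,C)\geq R$, the union of some two classes has $\nu_y$-measure greater than $1-\delta$.

\smallskip
\emph{Step 3: each pair of classes is seen only near $C$.}
We say that $y\in\Gamma$ \emph{sees} a pair of distinct classes $E,E'$ if both have $\nu_y$-measure at least $1/(4N)$.
Suppose that vertices $y_i$ with $d(y_i,C)\to\infty$ all see $E,E'$.
Choose $c_i\in C$ with $|c_iy_i|=d(y_i,C)$.
After passing to a subsequence, $c_iy_i$ converges to a point $\xi\in Z$. Since $1$ is a point of $C$ closest to $c_iy_i$, we have $\xi\notin P$.
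By (H4), every neighborhood of $\xi$ meets both $c_iE$ and $c_iE'$ for large $i$.
Some translate $cu$ takes two different values on $E$ and $E'$, and $c_icu$ takes the same two values on $c_iE$ and $c_iE'$.
This contradicts equicontinuity at $\xi$.

Thus each pair is seen only from a bounded neighborhood of $C$.
Each vertex sees finitely many pairs, and there are finitely many $C$-orbits of vertices at distance $R$ from $C$.
So there is $R'\geq R$ such that a pair seen from a vertex at distance $R$ from $C$ is never seen from distance greater than $R'$.

\smallskip
\emph{Step 4: the set $P$ separates $Z$.}
By Step 2, some class $E$ has positive measure. It does not have full measure, because $u$ is continuous and non-constant on $Z\setminus P$.
Along the random walk, the bounded harmonic function $h(y)=\nu_y(E)$ converges to $1$ if the limit point lies in $E$, and to $0$ otherwise.
So $h$ takes values on both sides of $1/2$, and we can form the sets $\Omega=\Omega_{1/2}$ and $\tau=\tau_{1/2}$ of Lemma~\ref{lem:cuts}.
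By Lemma~\ref{lem:cuts}(a) and (H4),
\[
\frac1{2N}\leq\nu_y(E)\leq1-\frac1{2N}\qquad\text{for all }y\in\tau.
\]

Let $y\in\tau$ with $d(y,C)\geq R$. Then $E$ is one of the two classes given by Step 2.
The other one, say $E_y$, has $\nu_y$-measure at least $1/(2N)-\delta\geq1/(4N)$, and every further class has measure less than $\delta$.
If $y'$ is an adjacent vertex of the same kind, then $\nu_{y'}(E_y)\geq1/(4N^2)>\delta$, so $E_{y'}=E_y$.
Therefore all the vertices of a component of $\tau\cap\{d(\cdot,C)\geq R\}$ see one and the same pair.
Since $\tau$ is connected, such a component either equals $\tau$ or contains a vertex at distance exactly $R$ from $C$.
By Step 3, the set $\tau$ lies in a bounded neighborhood of $C$.

If $\Omega$ and $\Gamma\setminus\Omega$ both accumulate at $\xi\in Z$, then so does $\tau$, because geodesics between points close to $\xi$ stay close to $\xi$.
Hence the limit sets of $\Omega$ and $\Gamma\setminus\Omega$ partition $Z\setminus P$ into two relatively closed subsets.
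Both are non-empty by Lemma~\ref{lem:cuts}(c). This contradicts Lemma~\ref{lem:duality}.
\end{proof}

\section{Cutting the boundary}\label{sec:cutting}

In this section we show that continuous tame functions on $Z$ are constant, and we deduce Theorem~\ref{thm:gap}.
The first two lemmas pull in opposite directions: level sets of tame functions have small intersections, but small sets cannot cut a level set.

\begin{lemma}\label{lem:fibers}
Let $u,v\colon Z\to\R$ be continuous and tame. For almost every $(s,t)\in\R^2$, the set $u^{-1}(s)\cap v^{-1}(t)$ is totally disconnected.
\end{lemma}
\begin{proof}
Cover $Z$ by the balls of radius $q^m$ centered at a maximal $q^m$-separated set.
To each such ball $B$ associate the rectangle $[\inf_Bu,\sup_Bu]\times[\inf_Bv,\sup_Bv]$, and let $n_m(s,t)$ be the number of rectangles containing $(s,t)$.
Then
\[
\int_{\R^2}n_m\leq\mathcal E_m(u)^{1/2}\,\mathcal E_m(v)^{1/2},
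\]
which grows at most polynomially.
So $\sum_mq^mn_m$ is integrable, and $q^mn_m(s,t)\to0$ almost everywhere.
The set $u^{-1}(s)\cap v^{-1}(t)$ is covered by $n_m(s,t)$ balls of radius $q^m$.
For almost every $(s,t)$ it therefore has zero one-dimensional Hausdorff measure, and is totally disconnected.
\end{proof}

\begin{lemma}\label{lem:walls}
Let $u\colon Z\to\R$ be continuous, and let $u(\alpha)<s<u(\beta)$. There is a closed set $M_s\subset u^{-1}(s)$ separating $\alpha$ from $\beta$ such that $M_s\setminus F$ is connected for every compact totally disconnected subset $F\subset M_s$, including the empty set.
\end{lemma}
\begin{proof}
Let $U$ be the component of $\{u<s\}$ containing $\alpha$, and let $V$ be the component of $Z\setminus\bar U$ containing $\beta$.
Both are open, since $Z$ is locally connected.
The set $M_s=\partial V$ is contained in $\partial U\subset u^{-1}(s)$ and separates $\alpha$ from $\beta$.

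The space $Z\setminus F$ is the union of the closed subsets $K_1=\bar V\setminus F$ and $K_2=Z\setminus(V\cup F)$, whose intersection is $M_s\setminus F$.
The set $K_1$ is connected, because it lies between $V$ and $\bar V$. For the same reason, $\bar U\setminus F$ is connected.
The set $K_2$ is the union of $\bar U\setminus F$ with the components $V'\neq V$ of $Z\setminus\bar U$.
Since $F$ does not separate $Z$, each $V'$ has a boundary point in $\bar U\setminus F$. Hence $K_2$ is connected too.
By Lemma~\ref{lem:duality} we have $\check H^1(Z\setminus F;\F_2)=0$, and the Mayer--Vietoris sequence shows that $K_1\cap K_2$ is connected.
\end{proof}

The following is a special case of the main theorem of \cite{Bow99}. Here $e(\Gamma,G)$ denotes the number of ends of the Schreier graph of a subgroup $G$.

\begin{lemma}[{\cite{Bow99}}]\label{lem:bowditch}
Let $\Gamma$ be a one-ended, torsion-free, finitely presented group with $e(\Gamma,G)=1$ for every infinite cyclic subgroup $G$. If $\Gamma$ acts as a minimal convergence group on a metrizable continuum, then every cut point is a parabolic fixed point.
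\end{lemma}

Our group satisfies these hypotheses. Indeed, if $G$ is trivial or infinite cyclic, then Poincar\'e duality and Shapiro's lemma give
\[
H^1(\Gamma;\F_2[\Gamma/G])\cong H_{n-1}(G;\F_2)=0,
\]
so $e(\Gamma,G)=1$.
In a torsion-free convergence group, a parabolic fixed point is the unique fixed point of some element. There are therefore only countably many of them.

\begin{lemma}\label{lem:constant}
Every continuous tame function $u\colon Z\to\R$ is constant.
\end{lemma}
\begin{proof}
Suppose that $u(\alpha)<u(\beta)$, and take the sets $M_s$ of Lemma~\ref{lem:walls} for $u(\alpha)<s<u(\beta)$.
Let $g\in\Gamma$, and suppose that $gu$ is not constant on $M_s$.
For every $t$ strictly between its extreme values on $M_s$, the compact set $M_s\cap(gu)^{-1}(t)$ disconnects $M_s$, so it is not totally disconnected.
By Lemma~\ref{lem:fibers} and Fubini's theorem, this happens only for a null set of levels $s$.
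Since $\Gamma$ is countable, there are uncountably many $s$ such that all the translates $gu$ are constant on $M_s$. We call these levels \emph{good}.

Let $Y$ be the space of connected components of the fibers of the map
\[
Z\to\R^\Gamma,\qquad\xi\mapsto(gu(\xi))_{g\in\Gamma}.
\]
By the monotone--light factorization theorem, $Y$ is a metrizable continuum. It is not a point, because $u$ is non-constant.
The group $\Gamma$ acts on $Y$, and the quotient map $Z\to Y$ is equivariant. By (H1), the action on $Y$ is a minimal convergence action.

If $s$ is good, then the connected set $M_s$ is mapped to a single point $y_s\in Y$.
The preimage of any other point of $Y$ is connected and disjoint from $M_s$. In the notation of Lemma~\ref{lem:walls}, it is therefore contained in $V$ or in $Z\setminus\bar V$.
This partitions $Y\setminus\{y_s\}$ into two open sets, which contain the images of $\beta$ and $\alpha$ respectively.
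So $y_s$ is a cut point.
Distinct levels give distinct points, because $u$ descends to $Y$.
Thus $Y$ has uncountably many cut points, contradicting Lemma~\ref{lem:bowditch}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
If $H^1(\Gamma;\U)\neq0$, then Lemma~\ref{lem:continuous} contradicts Lemma~\ref{lem:constant}.
Hence $H^1(Y;\U)=H^1(\Gamma;\U)=0$ for every finite connected CW complex $Y$ with fundamental group $\Gamma$, and $\Delta_1$ is invertible by Lemma~\ref{lem:ultra}.

The operator $\Delta_1$ is then an invertible matrix over the reduced $C^*$-algebra of $\Gamma$.
So it remains invertible in every representation weakly contained in the regular one, and the first cohomology with these coefficients vanishes.
\end{proof}

\begin{rem}
For $n=3$, all the steps remain valid except the vanishing of $\check H^1$ in Lemma~\ref{lem:duality} and its consequences, Lemmas~\ref{lem:walls} and~\ref{lem:constant}. Smooth functions on the round 2-sphere are tame, and their level curves can be disconnected by two points.
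\end{rem}

\section{Computing the signature}\label{sec:signature}

In this section we deduce Theorem~\ref{thm:strict} from Theorem~\ref{thm:gap}.

Let $X$ be as in Theorem~\ref{thm:strict}, and set $\Gamma=\pi_1(X)$.
Let $\A$ be the reduced $C^*$-algebra of $\Gamma$, with its faithful trace $\tr$.
Poincar\'e duality makes $C^*(X;\A)$ a 4-dimensional Hermitian Poincar\'e complex of finitely generated projective $\A$-modules.
Such a complex has a Mishchenko signature in $K_0(\A)$, which is invariant under chain homotopy equivalence \cite{HR05}. For $C^*(X;\A)$ we denote it by $\Sig(X)$.
If the complex is a single module $H$ in the middle degree, its signature is $[H^+]-[H^-]$, where $H=H^+\oplus H^-$ is the decomposition of the form into positive and negative definite parts.

\begin{lemma}\label{lem:signature}
We have $\tr\Sig(X)=\sigma(X)$, and $\Sig(X)$ is not an integer multiple of $[\A]$.
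\end{lemma}
\begin{proof}
By stable smoothing \cite{FQ90}, there is a closed simply connected topological 4-manifold $V$ such that $X'=X\#V$ is smoothable.
Then $\Sig(X')=\Sig(X)+\sigma(V)[\A]$.

Let $c\colon X'\to X$ be the collapsing map, and let $[D]\in K_0(X')$ be the class of the signature operator.
Since $X$ is a classifying space for $\Gamma$, we have the assembly map $\mu\colon K_0(X)\to K_0(\A)$, which sends the class of a point to $[\A]$.
By the theorem of Mishchenko and Kasparov, $\Sig(X')=\mu(c_*[D])$, see \cite{HR05}.
Atiyah's $L^2$-index theorem \cite{Ati76} gives $\tr\Sig(X')=\sigma(X')$, and the first claim follows.

The degree 4 component of the Chern character of $[D]$ is a non-zero multiple of $[X']$, and $c$ has degree one.
So $c_*[D]$ is not a multiple of the class of a point.
The map $\mu$ is injective, because torsion-free hyperbolic groups satisfy the Baum--Connes conjecture \cite{Laf02, MY02}. The second claim follows.
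\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:strict}]
We compute cochains using a finite 4-dimensional CW complex homotopy equivalent to $X$.
The operator $\Delta_0$ is invertible because $\Gamma$ is non-amenable, and $\Delta_1$ is invertible by Theorem~\ref{thm:gap}.
The chain complex is the adjoint of the cochain complex, so $H_0(X;\U)=H_1(X;\U)=0$.
Poincar\'e duality gives $H^4(X;\U)=H^3(X;\U)=0$, and Lemma~\ref{lem:ultra} shows that $\Delta_3$ and $\Delta_4$ are invertible as well.

Write $d_i\colon C^i(X;\A)\to C^{i+1}(X;\A)$ for the differentials. The orthogonal projection onto $H=\ker\Delta_2$ is
\[
1-d_1\Delta_1^{-1}d_1^*-d_2^*\Delta_3^{-1}d_2,
\]
which is a matrix over $\A$.
Hence $H$ is a finitely generated projective $\A$-module, and $C^*(X;\A)$ is the direct sum of $H$, placed in degree 2, and a contractible complex.
Decomposing $H$ with respect to the intersection form, we obtain in $K_0(\A)$
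\[
[H^+]+[H^-]=\chi(X)\,[\A],\qquad[H^+]-[H^-]=\Sig(X).
\]
If $H^+$ or $H^-$ were zero, then $\Sig(X)$ would equal $\pm\chi(X)[\A]$, contradicting Lemma~\ref{lem:signature}.
So both modules are non-zero. Since the trace is faithful,
\[
\frac{\chi(X)\pm\sigma(X)}{2}=\tr[H^\pm]>0.
\]
Finally, $\chi(X)$ and $\sigma(X)$ have the same parity, so $\chi(X)\geq|\sigma(X)|+2$.
\end{proof}

\begin{rem}\label{rem:capovilla}
We explain our reservation about \cite{Cap25}, using the conventions of that paper.
Let $T(\varphi)$ be the torus bundle with monodromy $\varphi\in\SL_2(\Z)$, let $B=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$, and let $\mathcal M$ be the Meyer function, so that $\mathcal M(B^k)=\operatorname{sign}(k)-k/3$ \cite{Mey73}.

If $W$ is a compact oriented 4-manifold with $\pi_1$-injective boundary, then the difference $\sigma(W)-\sigma^{(2)}(W)$ between its signature and its $L^2$-signature is a sum of invariants of the boundary components. Up to sign, these are the Cheeger--Gromov invariants \cite{CG85, CW03}.
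Let $\rho(\varphi)$ be the contribution of $T(\varphi)$.
A torus bundle over a pair of pants is $L^2$-acyclic, so its signature is the sum of the values of $\rho$ on its three boundary monodromies.
By Meyer's formula, the same holds for $\mathcal M$.
Hence $\rho-\mathcal M$ is a homomorphism $\SL_2(\Z)\to\R$, and must vanish.

It follows that an $L^2$-acyclic aspherical filling of $T(B^k)$ has signature $\operatorname{sign}(k)-k/3$.
The fillings of $T(B^{2k})$ in \cite[Corollary~3.2]{Cap25} are stated to have signature $1$ for every $k\geq1$, and they are $L^2$-acyclic by the argument of \cite[Remark~3.3]{Cap25}. These two properties are incompatible.

The same computation shows that $T(B)$ has no aspherical filling with $\chi=0$. Such a filling would be $L^2$-acyclic, by \cite{OAI26} applied to its double, and would have signature $2/3$.
\end{rem}

\begin{thebibliography}{BHK01}

\bibitem[And85]{And85} M.~T. Anderson, \emph{$L^2$ harmonic forms and a conjecture of Dodziuk--Singer}, Bull. Amer. Math. Soc. \textbf{13} (1985).

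\bibitem[Ati76]{Ati76} M.~F. Atiyah, \emph{Elliptic operators, discrete groups and von Neumann algebras}, Ast\'erisque \textbf{32--33} (1976).

\bibitem[Bes96]{Bes96} M.~Bestvina, \emph{Local homology properties of boundaries of groups}, Michigan Math. J. \textbf{43} (1996).

\bibitem[BF92]{BF92} M.~Bestvina and M.~Feighn, \emph{A combination theorem for negatively curved groups}, J. Differential Geom. \textbf{35} (1992).

\bibitem[BM91]{BM91} M.~Bestvina and G.~Mess, \emph{The boundary of negatively curved groups}, J. Amer. Math. Soc. \textbf{4} (1991).

\bibitem[BHK01]{BHK01} M.~Bonk, J.~Heinonen and P.~Koskela, \emph{Uniformizing Gromov hyperbolic spaces}, Ast\'erisque \textbf{270} (2001).

\bibitem[BS00]{BS00} M.~Bonk and O.~Schramm, \emph{Embeddings of Gromov hyperbolic spaces}, Geom. Funct. Anal. \textbf{10} (2000).

\bibitem[BK15]{BK15} M.~Bourdon and B.~Kleiner, \emph{Some applications of $\ell_p$-cohomology to boundaries of Gromov hyperbolic spaces}, Groups Geom. Dyn. \textbf{9} (2015).

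\bibitem[Bow99]{Bow99} B.~H. Bowditch, \emph{Connectedness properties of limit sets}, Trans. Amer. Math. Soc. \textbf{351} (1999), 3673--3686.

\bibitem[Bre97]{Bre97} G.~E. Bredon, \emph{Sheaf theory}, second edition, Springer, 1997.

\bibitem[Cap25]{Cap25} P.~Capovilla, \emph{Aspherical 4-manifolds with positive Euler characteristic and their geography}, arXiv:2511.15577.

\bibitem[CW03]{CW03} S.~Chang and S.~Weinberger, \emph{On invariants of Hirzebruch and Cheeger--Gromov}, Geom. Topol. \textbf{7} (2003).

\bibitem[CG85]{CG85} J.~Cheeger and M.~Gromov, \emph{Bounds on the von Neumann dimension of $L^2$-cohomology and the Gauss--Bonnet theorem for open manifolds}, J. Differential Geom. \textbf{21} (1985).

\bibitem[Che55]{Che55} S.-S. Chern, \emph{On curvature and characteristic classes of a Riemann manifold}, Abh. Math. Sem. Univ. Hamburg \textbf{20} (1955).

\bibitem[DX84]{DX84} H.~Donnelly and F.~Xavier, \emph{On the differential form spectrum of negatively curved Riemannian manifolds}, Amer. J. Math. \textbf{106} (1984).

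\bibitem[Edm20]{Edm20} A.~L. Edmonds, \emph{Aspherical 4-manifolds of odd Euler characteristic}, Proc. Amer. Math. Soc. \textbf{148} (2020).

\bibitem[FQ90]{FQ90} M.~H. Freedman and F.~Quinn, \emph{Topology of 4-manifolds}, Princeton University Press, 1990.

\bibitem[Gro91]{Gro91} M.~Gromov, \emph{K\"ahler hyperbolicity and $L_2$-Hodge theory}, J. Differential Geom. \textbf{33} (1991).

\bibitem[GS91]{GS91} M.~Gromov and M.~A. Shubin, \emph{Von Neumann spectra near zero}, Geom. Funct. Anal. \textbf{1} (1991).

\bibitem[dlH88]{dlH88} P.~de~la Harpe, \emph{Groupes hyperboliques, alg\`ebres d'op\'erateurs et un th\'eor\`eme de Jolissaint}, C. R. Acad. Sci. Paris \textbf{307} (1988).

\bibitem[HR05]{HR05} N.~Higson and J.~Roe, \emph{Mapping surgery to analysis I, II}, K-Theory \textbf{33} (2005).

\bibitem[Jol90]{Jol90} P.~Jolissaint, \emph{Rapidly decreasing functions in reduced $C^*$-algebras of groups}, Trans. Amer. Math. Soc. \textbf{317} (1990).

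\bibitem[Kai00]{Kai00} V.~A. Kaimanovich, \emph{The Poisson formula for groups with hyperbolic properties}, Ann. of Math. \textbf{152} (2000).

\bibitem[Laf02]{Laf02} V.~Lafforgue, \emph{$K$-th\'eorie bivariante pour les alg\`ebres de Banach et conjecture de Baum--Connes}, Invent. Math. \textbf{149} (2002).

\bibitem[Lot96]{Lot96} J.~Lott, \emph{The zero-in-the-spectrum question}, Enseign. Math. \textbf{42} (1996).

\bibitem[L\"uc02]{Lue02} W.~L\"uck, \emph{$L^2$-invariants: theory and applications to geometry and $K$-theory}, Springer, 2002.

\bibitem[Mey73]{Mey73} W.~Meyer, \emph{Die Signatur von Fl\"achenb\"undeln}, Math. Ann. \textbf{201} (1973).

\bibitem[MY02]{MY02} I.~Mineyev and G.~Yu, \emph{The Baum--Connes conjecture for hyperbolic groups}, Invent. Math. \textbf{149} (2002).

\bibitem[Mum79]{Mum79} D.~Mumford, \emph{An algebraic surface with $K$ ample, $(K^2)=9$, $p_g=q=0$}, Amer. J. Math. \textbf{101} (1979).

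\bibitem[OAI26]{OAI26} OpenAI, \emph{The Singer conjecture in dimension four}, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem[Swa96]{Swa96} G.~A. Swarup, \emph{On the cut point conjecture}, Electron. Res. Announc. Amer. Math. Soc. \textbf{2} (1996).

\end{thebibliography}

\end{document}
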